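\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pb}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\renewcommand{\O}{\mathcal O}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\RD}{RD}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
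\theoremstyle{definition}
\newtheorem{para}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\title{Fano varieties and resolvent problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kronecker and Klein asked how many parameters can be removed from the general polynomial of degree $n$ by a rational change of variables. We prove that the answer is $O(\sqrt n)$: the essential dimensions of $S_n$ and $A_n$ over $\CC$ are at least $n-C\sqrt n$. The same bound holds for the modular $S_n$-covers of level $2$ considered by Farb, Kisin and Wolfson.

We deduce this from a theorem in birational geometry whose error term has the optimal order. The least dimension of a rationally connected variety with a faithful action of $A_n$, or of $S_n$, is $n-\Theta(\sqrt n)$. It follows that the saving of $\sqrt n$ variables in the Reichstein--Scavia bound on resolvent degree is, up to a constant factor, the most that a rationally connected normal form can give.
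\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical way to simplify the general polynomial of degree $n$ is to move its roots onto a variety of small dimension on which $S_n$ or $A_n$ acts. Klein used the icosahedral action on $\Pb^1$ for the quintic, and actions on $\Pb^2$ and $\Pb^3$ for the sextic and the septic. Tschirnhaus transformations use the complete intersections
\[
X_{n,k}:=\Big\{\sum_i x_i=\sum_i x_i^2=\cdots=\sum_i x_i^k=0\Big\}\subset\Pb^{n-1},
\]
which are Fano until $k$ reaches about $\sqrt{2n}$. In this paper we show that no rationally connected variety does substantially better, and we apply this to the resolvent problems of Kronecker, Klein and Hilbert. We work over $\CC$.

\medskip
\noindent
{\bf Essential dimension of the general polynomial.} Let a finite group $G$ act faithfully on a variety $X$. The {\em essential dimension} of the cover $X\to X/G$ is the least transcendence degree of a $G$-stable subfield of $\CC(X)$ on which $G$ acts faithfully. For a faithful linear representation $X$ it depends only on $G$, and is denoted $\ed(G)$. Thus $\ed(S_n)$ is the number of parameters to which the general polynomial of degree $n$ can be reduced by a rational change of variables.

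Buhler and Reichstein \cite{BR} proved that $\lfloor n/2\rfloor\le\ed(S_n)\le n-3$ for $n\geq 5$. Duncan \cite{Dun} raised the lower bound to $\lfloor (n+1)/2\rfloor$ for $n\ge7$. Methods that work at one prime at a time cannot pass $n/2$, since the essential dimension of $S_n$ at $p$ is $\lfloor n/p\rfloor$ \cite{MR}.

Farb, Kisin and Wolfson \cite{FKW} compared the general polynomial with modular functions. Let $g=\lceil n/2\rceil-1$, and let $\A_{g,2}$ be the moduli space of principally polarized abelian $g$-folds with full level $2$ structure. The group $S_n$ acts on it through the Jordan--Dickson embedding $S_n\subset\Sp_{2g}(\mathbb F_2)$. By \cite[Theorem 1]{FKW}, the resulting cover has essential dimension $\lfloor n/2\rfloor$ at $2$. We show that the essential dimension itself is almost twice as large.

\begin{ithm}\label{it:ed}
There is an absolute constant $C$ such that for all $n\ge5$,
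\[
\ed(S_n)\ge\ed(A_n)\ge n-C\sqrt n .
\]
The cover $\A_{g,2}\to\A_{g,2}/S_n$ also has essential dimension at least $n-C\sqrt n$.
\end{ithm}

\medskip
\noindent
{\bf Rationally connected normal forms.} Let $\rc(G)$ be the least dimension of a rationally connected variety on which $G$ acts faithfully. Clearly $\rc(G)\le\ed(G)$. The study of such actions in dimensions $2$ and $3$ is the basis of Serre's computation of $\ed(A_6)$ \cite{Se} and Duncan's computation of $\ed(A_7)$. For large $n$, Esser, Ji and Moraga \cite{EJM} bounded $\rc(A_n)$ below by roughly $\sqrt n$ and above by roughly $n-\sqrt{2n}$. Koll\'ar and Zhuang \cite{KZ} improved the lower bound to $(n-3)/4$. Theorem~\ref{it:ed} is a consequence of our main result.

\begin{ithm}\label{it:rc}
There is an absolute constant $C$ such that for all $n\ge5$,
\[
n-C\sqrt n\ \le\ \rc(A_n)\ \le\ \rc(S_n)\ \le\ n-\sqrt{2n}+\tfrac12 .
\]
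\end{ithm}

The upper bound comes from $X_{n,k}$, as in \cite{EJM}; the lower bound is what is new. It shows in particular that if $A_n$ embeds in the Cremona group of rank $d$, then $n\le d+O(\sqrt d)$.

Theorem~\ref{it:rc} also bears on solutions that use accessory irrationalities. Reichstein and Scavia \cite{RS} recently proved that the resolvent degree of the general polynomial satisfies
\[
\RD(n)\le n-2-\lfloor\sqrt{n-2}\rfloor .
\]
Their normal forms are Fano varieties $X_{n,k}$. Normal forms in general are axiomatized in \cite{FKW} as {\em $\E$-versal} covers, where $\E$ is a class of accessory irrationalities, and that paper raises the problem of understanding their geometry. We find that a saving of larger order than $\sqrt n$ would require varieties of a different kind.

\begin{icor}\label{ic:normal}
Let $\E$ be any class of accessory irrationalities, and let $X\to X/A_n$ be an $\E$-versal cover with $\dim X<n-C\sqrt n$. Then $X$ equivariantly dominates an $\E$-versal $A_n$-variety that is not uniruled.
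\end{icor}

Our constant $C$ is effective but very large. We do not decide whether $\ed(S_n)=n-3$, and we obtain no lower bound on $\RD(n)$ itself.

\medskip
\noindent
{\bf Methods.} Let $Y$ be a Fano variety of least dimension with a faithful $A_n$-action. If $Y=X_{n,k}$, then each coordinate $x_i$ that we fix lowers the dimension by one. A general $Y$ has no such coordinates, and the proof constructs a substitute for them.

In \S\ref{s:orbit} we bound the growth of anticanonical sections by reduction mod $p$, using Frobenius jets as in Musta\c t\u a--Schwede \cite{MS}. In \S\ref{s:filt} we attach to the generic point of $Y$ a convex functional on the filtrations of a linear system. It is a pointwise, finite-dimensional version of the $H$-functional of K-stability \cite{HL,BLXZ}, and the idea of deriving convexity from the summation formula for multiplier ideals is due to Xu and Zhuang \cite{XZ}. As in Kempf's theory \cite{Ke}, a minimizer is unique and hence rational. Its field of definition is a subfield of $\CC(Y)$. We let the minimizer vary over a simplex of symmetry constraints, and a topological argument of Helly type produces a long chain of subfields. (Helly's theorem is applied to generating sets of groups, for another purpose, in \cite{Fa}.) In \S\ref{s:alt} we use the representation theory of $A_n$ to show that this argument applies to the subgroups $A_k$ once $k$ is a large multiple of $\sqrt n$. This gives a recursion for $\rc(A_n)$.

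\section{Anticanonical sections along an orbit}\label{s:orbit}

\subsection{Orbit ranks}

\begin{para}
Varieties are irreducible, and subfields of a function field over $\CC$ are assumed to contain $\CC$. A variety is called rationally connected if it has a smooth projective model that is. This property passes to images under dominant rational maps. Fix $n\ge5$, and set $G=A_n$ and $d=\rc(G)$, so that $1\le d<n$.
\end{para}

\begin{lemma}\label{l:fano}
There is a $d$-dimensional Fano variety $Y$ with terminal singularities on which $G$ acts faithfully. Moreover, $G$ acts trivially on every $G$-stable subfield of $\CC(Y)$ of transcendence degree less than $d$.
\end{lemma}
\begin{proof}
The equivariant minimal model program \cite{BCHM,Pr} turns a rationally connected faithful $G$-variety of dimension $d$ into a $G$-Mori fiber space $Y\to S$. The second assertion holds because $G$ is simple and $d$ is minimal. So $G$ acts trivially on $S$, and faithfully on a general fiber. This fiber is a terminal Fano variety, hence rationally connected \cite{Zh}. By minimality $S$ is a point.
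\end{proof}

\begin{para}
Let $F=\CC(Y)$. Choose a nonzero $G$-invariant rational $d$-form $\omega$, and put
\[
R_m:=\{f\in F:\dv f\ge m\dv\omega\}\cong H^0(Y,-mK_Y),\qquad D(m):=\dim R_m .
\]
Let $U\subset Y$ be a smooth, affine, $G$-stable dense open subset on which $G$ acts freely and $\omega$ has no zeros or poles. Then $R_m\subset\O(U)$. Fix $t_0$ such that $-t_0K_Y$ is Cartier and very ample, and $R_t\ne0$ for all $t\ge t_0$.

For a subgroup $H\subset G$, let $\rk_H(m)$ be the dimension of the $F^H$-span of $R_m$. By Galois theory, this is the maximal rank of the evaluation map $R_m\to\CC^{Hy}$ for $y\in U$. The maximum is attained for general $y$. For $m\gg0$ we have $\rk_H(m)=|H|$.
\end{para}

\begin{lemma}\label{l:rank}
Let $H\subset G$ be a subgroup.
\begin{enumerate}
\item We have $\sum\dim\rho\le\rk_H(m)\le\sum(\dim\rho)^2$, where $\rho$ runs over the distinct irreducible representations of $H$ occurring in $R_m$.
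\item We have $\rk_G(m)\le[G:H]\rk_H(m)$. If $H=H_1\times H_2$, then $\rk_H(m)\le\rk_{H_1}(m)^2\rk_{H_2}(m)^2$.
\item $\rk_H(l)\dim R_m^H\le D(m+l)$.
\item $\rk_H(l)\,D(m)\le\rk_H(m)\,D(m+l)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For general $y$, the image of $R_m$ in $\CC^{Hy}$ is a subrepresentation of the regular representation with the same irreducible constituents as $R_m$. This gives (1) and the second part of (2). The first part of (2) follows by splitting a $G$-orbit into $H$-orbits. For (3), multiply a basis of $R_m^H$ by elements of $R_l$ that are independent over $F^H$.

For (4), let $W_0=R_m$. If $W_{i-1}\ne0$, choose $0\ne f_i\in W_{i-1}$, and then a general point $y_i$, so that $f_i$ has no zero on $Hy_i$. Let $W_i\subset W_{i-1}$ be the subspace vanishing on $Hy_i$. Each step lowers the dimension by at most $\rk_H(m)$, so there are at least $D(m)/\rk_H(m)$ steps. The subspace $f_iR_l\subset R_{m+l}$ vanishes on $Hy_1,\dots,Hy_{i-1}$ and has rank $\rk_H(l)$ on $Hy_i$. So each step contributes $\rk_H(l)$ to $D(m+l)$.
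\end{proof}

\subsection{Reduction mod $p$}

\begin{para}
Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\CC$. Call $x\in U(\Omega)$ {\em generic} if it lies over the generic point of $Y$. Such a point identifies $F$ with a subfield $\CC(x)\subset\Omega$, and $\Aut(\Omega/\CC)$ permutes the generic points transitively.

A {\em divisor of degree $b$ over $\CC(x)$} is a divisor $B=a\dv f$ on $U_\Omega$, where $a\in\Q_{>0}$, $0\ne f\in R_m\otimes\CC(x)$ and $b=am$. Let $c^*$ be the infimum of the degrees of those $B$ that are log canonical (lc) at $x$ and have $\{x\}$ as an lc center. It does not depend on $x$, and $c^*\le dt_0$. Set
\[
c:=\lfloor c^*\rfloor+1 .
\]
\end{para}

\begin{para}\label{p:red}
Spread out any finite amount of our data over a finitely generated subring of $\CC$. A statement holds {\em for almost all reductions} if it holds on the geometric fibers over the closed points of a dense open subset of the spectrum. We write $Y'$ for such a fiber, $\kk$ for its ground field, $p$ for the characteristic, and $F',R'_m,D'(m)$ for the analogues of $F,R_m,D(m)$. For almost all reductions, $p$ is as large as we like, $Y'$ is normal, $t_0$ retains its two properties, and $R'_m$ is the reduction of $R_m$ for any given finite set of $m$.

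For $q=p^e$, the $e$-th power of the Cartier operator sends $f\omega$ to $T_q(f)\omega$, where $T_q:F'\to F'$ is a nonzero additive map with $T_q(f^qg)=fT_q(g)$. Since it preserves regularity of forms along each prime divisor,
\begin{equation}\label{e:trace}
T_q(R'_{qm+q-1})\subset R'_m\qquad(m\ge0).
\end{equation}
If $s_1,\dots,s_{q^d}$ is a basis of $F'$ over $F'^q$, then $f\mapsto(T_q(s_if))_i$ is injective.

We use two standard facts. Let $X$ be a smooth variety, $Z\subset X$ a subvariety, and $f$ a regular function. Let $\gm$ be the maximal ideal of the local ring at the generic point of the reduction of $Z$, and let $\gm^{[p]}$ be its Frobenius power.
\begin{itemize}
\item[(a)] If $(X,a\dv f)$ is klt at the generic point of $Z$, then $f^{\lceil ap\rceil}\notin\gm^{[p]}$ for almost all reductions.
\item[(b)] Let $v$ be the order of vanishing along a divisor over $X$ whose center contains $Z$, and let $A(v)$ be its log discrepancy. For almost all reductions, every $g$ in the local ring with $v(g)\ge pA(v)$ lies in $\gm^{[p]}$.
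\end{itemize}
For (a), choose $a'>a$ for which the pair is still klt. By \cite{HY}, for almost all reductions $f^{\lceil a'q\rceil}\notin\gm^{[q]}$ for $q\gg0$. This implies (a) once $\lceil ap\rceil\le a'p$. Statement (b) is the fact that $F$-pure pairs are lc \cite{HW}.

We apply these facts on open subsets of $U\times U$, with $Z$ the graph of an element $h\in G$. The local ring of $Z$ is then that of $U_{\CC(x)}$ at the point $hx$. We denote its reduction by $(\O_{hx},\gm_{hx})$. Note that
\begin{equation}\label{e:jets}
\O_x/\gm_x^{[p]}=F'\otimes_{F'^p}F'.
\end{equation}
\end{para}

\begin{lemma}\label{l:span}
Let $b>c^*$. For almost all reductions, $R'_t$ spans $F'$ over $F'^p$ for every $t\ge bp$.
\end{lemma}
\begin{proof}
Choose $B=a\dv f$ of degree $am<b$ that is lc at $x$, and an lc place $v$ with center $x$, so that $av(f)=A(v)$. Fix a small rational $\epsilon>0$. By (a), $f^{\lceil(a-\epsilon)p\rceil}\notin\gm_x^{[p]}$. The ideal $\gm_x$ has generators in $R'_{t_0}\otimes F'$. Multiply $f^{\lceil(a-\epsilon)p\rceil}$ by as many of these as possible, with repetitions, while staying outside $\gm_x^{[p]}$. By (b), the number of factors is less than $\epsilon pv(f)$. The product $g$ is a nonzero element of the socle of the ring \eqref{e:jets}. It lies in $R'_{t_1}\otimes F'$ for some $t_1$, and $t_1+t_0\le bp$ if $\epsilon$ is small and $p$ is large.

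Suppose that $R'_{t_1}$ is killed by a nonzero $F'^p$-linear map $\tau:F'\to F'^p$. Then $\tau\otimes1$ kills $g$, and hence the ideal generated by $g$, which consists of scalar multiples of $g$. But the form $(f_1,f_2)\mapsto\tau(f_1f_2)$ is nondegenerate, and remains so after extending scalars. This is a contradiction. So $R'_{t_1}$ spans, and therefore so does $R'_t$ for all $t\ge t_1+t_0$.
\end{proof}

\begin{prop}\label{p:growth}
We have $c\le2c^*$. If $m,l\ge4c$, then $D(m)>0$ and
\[
D(m+l)\le(1+4l/m)^nD(m).
\]
\end{prop}
\begin{proof}
For the first claim it suffices to show that $c^*\ge1/2$. Suppose that $c^*<b<1/2$. For $bp\le t\le p-1-bp$, both $R'_t$ and $R'_{p-1-t}$ span $F'$ over $F'^p$. Choose a basis $s_i$ inside $R'_{p-1-t}$. By \eqref{e:trace} with $m=0$, the map $f\mapsto(T_p(s_if))_i$ embeds $R'_t$ semilinearly in $\kk^{p^d}$. So $D'(t)=p^d$ throughout this range, whose length exceeds $t_0$ for large $p$. This is impossible: $D'(t+t_0)>D'(t)$, because $D'(t_0)\ge2$ and $\kk$ is algebraically closed in $F'$.

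Now fix a reduction for which Lemma~\ref{l:span} holds with $b=c$, and for which $D'$ agrees with $D$ at $m$ and $m+l$. The limit $\nu=\lim D'(t)/t^d$ exists and is positive. Let $q=p^e$. The products $f_0f_1^p\cdots f_{e-1}^{p^{e-1}}$ with $f_i\in R'_{cp}$ span $F'$ over $F'^q$. They have degree $c(p+\cdots+p^e)\le2cq$, and we are free to raise the degree of $f_0$. So $R'_{2cq}$ contains a basis $s_i$ of $F'$ over $F'^q$. For $t>2c$, the injective maps $(f_i)\mapsto\sum f_i^qs_i$ and $f\mapsto(T_q(s_if))_i$ give
\[
D'(qt+q-1-2cq)\le q^dD'(t)\le D'(qt+2cq).
\]
Letting $e\to\infty$, we obtain $\nu(t-2c)^d\le D'(t)\le\nu(t+2c)^d$. The proposition follows, since $d<n$ and $(m+l+2c)/(m-2c)\le1+4l/m$.
\end{proof}

\begin{prop}\label{p:sep}
Let $H\subset G$. Suppose that a divisor of degree $b$ over $\CC(x)$ is klt at $x$, and is not lc at $hx$ for any $h\in H\setminus\{1\}$. Then $\rk_H(l)=|H|$ for every integer $l\ge b+c$.
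\end{prop}
\begin{proof}
Write the divisor as $a\dv f$ with $f\in R_m\otimes\CC(x)$. By (a) and (b), for almost all reductions $g=f^{\lceil ap\rceil}$ lies in $\gm_{hx}^{[p]}$ for all $h\ne1$, but not in $\gm_x^{[p]}$. Let $t=pl+p-1-m\lceil ap\rceil$. For large $p$ we have $t\ge cp$. By Lemma~\ref{l:span} and \eqref{e:jets}, $R'_t\otimes F'$ surjects onto $\O_x/\gm_x^{[p]}$.

Extend scalars from $F'$ to its algebraic closure $\Omega'$. The Cartier operator extends semilinearly, and at a closed point $y$ of the reduction of $U$ it satisfies
\[
\gm_y^{[p]}=\{z\in\O_y:T_p(z\O_y)\subset\gm_y\}.
\]
So there is $s\in R'_t\otimes\Omega'$ such that $T_p(sg)$ is nonzero at $x$ and vanishes at the other points of $Hx$. By \eqref{e:trace}, $T_p(sg)\in R'_l\otimes\Omega'$. Its $H$-translates show that $R'_l$ has rank $|H|$ on $Hx$. Rank cannot increase under reduction, so $\rk_H(l)=|H|$.
\end{proof}

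\section{Filtrations and subfields}\label{s:filt}

Throughout this section we fix $m\ge1$ with $R_m\ne0$, and a rational number $\kappa>0$. Let $V=R_m\otimes\Omega$.

\subsection{A convex functional}

\begin{para}
A {\em filtration} is a function $\lambda:V\setminus\{0\}\to\RR$ such that each $V^{\ge a}:=\{\lambda\ge a\}\cup\{0\}$ is a subspace. A basis $(f_i)$ of $V$ is {\em adapted} to $\lambda$ if each $V^{\ge a}$ is spanned by some of the $f_i$. Any two filtrations $\lambda,\lambda'$ have a common adapted basis, and one sets
\[
\dist(\lambda,\lambda')^2=\sum_i(\lambda(f_i)-\lambda'(f_i))^2 .
\]
This makes the set $\B$ of filtrations a complete CAT(0) space: it is the product of $\RR$ with the Euclidean cone over the spherical building of $V$ (see \cite[Chapter II.10A]{BH}). Geodesics are given by linear interpolation in a common adapted basis. The groups $G$ and $\Aut(\Omega/\CC)$ act on $\B$ by commuting isometries, and fix the filtration $0$.

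Let $a_1<\cdots<a_e$ be the values of $\lambda$, and let $\ga_j\subset\O(U_\Omega)$ be the ideal generated by $V^{\ge a_j}$. Let $y\in U(\Omega)$ be a point at which some element of $V$ is nonzero, for example a generic point. Let $P_y$ be the set of $w\in\RR_{\ge0}^e$ with $\sum w_j=1$ such that the pair $(U_\Omega,\prod\ga_j^{\kappa w_j})$ is lc at $y$. This is a rational polytope containing $(1,0,\dots,0)$. Define
\[
\mu_y(\lambda):=\max_{w\in P_y}\sum_jw_ja_j,\qquad
\Phi_y(\lambda):=\mu_y(\lambda)+\sum_i\exp(-\lambda(f_i))-1,
\]
where $(f_i)$ is an adapted basis. We have $\mu_{gy}(g\lambda)=\mu_y(\lambda)$ for $g\in G$, and $\mu_y(\lambda+a)=\mu_y(\lambda)+a$ for $a\in\RR$.
\end{para}

\begin{lemma}\label{l:convex}
The function $\Phi_y$ is continuous and convex, and its sublevel sets are bounded. It has a unique minimizer $\lambda$ on each nonempty closed convex set $\K\subset\B$. For each bounded subset of $\B$ there is $\eta>0$, independent of $\K$, such that
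\begin{equation}\label{e:strong}
\eta\dist(\lambda,\lambda')^2\le\Phi_y(\lambda')-\Phi_y(\lambda)
\end{equation}
whenever $\lambda'\in\K$ and both $\lambda,\lambda'$ lie in that subset.
\end{lemma}
\begin{proof}
We claim that for any filtration $\lambda$ and any adapted basis $(f_i)$,
\begin{equation}\label{e:basis}
\mu_y(\lambda)=\max\Big\{\sum z_i\lambda(f_i):z_i\ge0,\ \sum z_i=1,\ \kappa\sum z_i\dv f_i\text{ is lc at }y\Big\}.
\end{equation}
The inequality $\ge$ holds because $f_i\in\ga_j$ when $\lambda(f_i)=a_j$. For the converse we use the summation formula for multiplier ideals \cite{JM}:
\[
\mathcal J\big((\mathfrak b_1+\cdots+\mathfrak b_s)^\alpha\,\mathfrak c^\beta\big)=\sum_{\alpha_1+\cdots+\alpha_s=\alpha}\mathcal J\big(\mathfrak b_1^{\alpha_1}\cdots\mathfrak b_s^{\alpha_s}\,\mathfrak c^\beta\big).
\]
If the left side is trivial at $y$, then so is one of the summands, and we may take its exponents to be rational when $\alpha$ is. The rational $w$ for which $\prod\ga_j^{\kappa w_j}$ is klt at $y$ are dense in $P_y$. For such a $w$, apply the formula to each $\ga_j$ in turn. This distributes the weight $w_j$ among the $f_i$ with $\lambda(f_i)\ge a_j$ and keeps the pair klt at $y$. This proves \eqref{e:basis}.

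The constraints in \eqref{e:basis} depend only on the basis. So $\mu_y$ is $1$-Lipschitz and convex along geodesics. The term $\sum\exp(-\lambda(f_i))$ is continuous, and is strongly convex on bounded sets.

The nonzero elements of $V$ have bounded multiplicity at $y$. So there is $\epsilon>0$, independent of $\lambda$, with $\mu_y(\lambda)\ge(1-\epsilon)a_1+\epsilon a_e$. Hence
\[
\Phi_y(\lambda)\ge a_1+\exp(-a_1)-1+\epsilon(a_e-a_1),
\]
and sublevel sets are bounded. Strong convexity, applied at midpoints, shows that a minimizing sequence in $\K$ is Cauchy. It also gives \eqref{e:strong}, and hence uniqueness.
\end{proof}

\begin{lemma}\label{l:value}
Let $x$ be generic and let $H\subset G$.
\begin{enumerate}
\item If $\mu_{hx}(\lambda)\le\mu_x(\lambda)$ for all $h\in H$, then $\rk_H(m)\le\exp\Phi_x(\lambda)$.
\item For each $\theta>0$ there is an $H$-invariant filtration $\lambda$ with
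\[
\exp\Phi_x(\lambda)\le\rk_H(m)^2\Big(\frac{e^{\theta/\kappa}}{1-e^{-\theta}}\Big)^d .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $a=\mu_x(\lambda)$ and $\Sigma=\sum\exp(-\lambda(f_i))$. If $f(y)\ne0$, then $\lambda(f)\le\mu_y(\lambda)$. So every $f$ with $\lambda(f)>a$ vanishes on $Hx$, and
\[
\rk_H(m)\le\#\{i:\lambda(f_i)\le a\}\le e^a\Sigma\le e^{a+\Sigma-1}.
\]

For (2), let $\lambda_0(f)=\theta\min_{h\in H}\ord_{hx}f$. A divisor that is lc at $x$ has multiplicity at most $d$ there, so $\mu_x(\lambda_0)\le\theta d/\kappa$. Taking leading terms along $Hx$ embeds the graded piece of weight $\theta t$ in a sum of $\binom{t+d-1}{d-1}$ copies of the regular representation of $H$. By Lemma~\ref{l:rank}(1), this piece has dimension at most $\binom{t+d-1}{d-1}\rk_H(m)^2$. Therefore
\[
\Sigma_0:=\sum\exp(-\lambda_0(f_i))\le\rk_H(m)^2(1-e^{-\theta})^{-d}.
\]
The filtration $\lambda=\lambda_0+\log\Sigma_0$ has $\Phi_x(\lambda)=\mu_x(\lambda_0)+\log\Sigma_0$, as required.
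\end{proof}

\subsection{The field of a minimizer}

\begin{para}\label{p:field}
Call $\K\subset\B$ {\em admissible} if it is nonempty, closed, convex and stable under $\Aut(\Omega/\CC)$. An example is the fixed set $\B^H$ of a subgroup $H\subset G$. For generic $x$, let $\lambda_\K(x)$ be the minimizer of $\Phi_x$ on $\K$. By uniqueness, $\sigma\lambda_\K(x)=\lambda_\K(\sigma x)$ for $\sigma\in\Aut(\Omega/\CC)$. So the minimum value, which we denote $\Phi(\K)$, does not depend on $x$. Neither do the values $a_j$ of the minimizer.

It also follows that the flag of $\lambda_\K(x)$ is defined over $\CC(x)$. It is thus the value at $x$ of a rational map $\varphi$ from $Y$ to a flag variety of $R_m$, and $\varphi$ does not depend on $x$. Let $E_\K\subset F$ be the function field of the image of $\varphi$, and let $\overline E_\K$ be its algebraic closure in $F$. If $g\in G$ preserves $\K$, then $\varphi$ is $g$-equivariant, so $g$ preserves $E_\K$.

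Let $x,y$ be generic, and let $\lambda=\lambda_\K(x)$. Since $\Phi_x$ and $\Phi_y$ have the same minimum on $\K$, uniqueness gives
\begin{equation}\label{e:fiber}
\mu_y(\lambda)\le\mu_x(\lambda)\iff\lambda_\K(y)=\lambda\iff\varphi(y)=\varphi(x).
\end{equation}
In particular, $g\in G$ fixes $E_\K$ pointwise if and only if $\mu_{gx}(\lambda)\le\mu_x(\lambda)$. With Lemma~\ref{l:value}(1), this shows:
\begin{equation}\label{e:trivial}
\text{if $H$ fixes $E_\K$ pointwise, then }\rk_H(m)\le\exp\Phi(\K).
\end{equation}
\end{para}

\begin{prop}\label{p:center}
Let $\K$ be admissible.
\begin{enumerate}
\item If $\kappa m<c^*$, then $\trdeg E_\K<d$.
\item Let $H\subset G$ be a simple subgroup that fixes $\lambda_\K(x)$. If $\rk_H(l)<|H|$ for some integer $l>\kappa m+c$, then $H$ fixes $\overline E_\K$ pointwise.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\lambda=\lambda_\K(x)$, and choose a rational $w\in P_x$ with $\sum w_ja_j=\mu_x(\lambda)$. The pair $(U_\Omega,\prod\ga_j^{\kappa w_j})$ is lc at $x$. If it is not klt at $x$, it has an lc center $Z$ through $x$ that is contained in all the others \cite[Proposition 1.5]{Ka}. If it is klt at $x$, set $Z=U_\Omega$. In both cases $Z$ is defined over $\CC(x)$.

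We claim that every element of $\overline E_\K$ is constant on $Z$. Fix a log resolution of the $\ga_j$. Each prime divisor on it imposes a linear inequality on the simplex of weights, and $P_y$ is cut out by the divisors whose images contain $y$. Let $P$ be the polytope cut out by those inequalities for $P_x$ that are equalities at $w$. It agrees with $P_x$ near $w$, so $w$ also maximizes $\sum w_ja_j$ on $P$. The divisors defining $P$ map onto lc centers through $x$, so their images contain $Z$. Hence $P_y\subset P$ and $\mu_y(\lambda)\le\mu_x(\lambda)$ for every generic $y$ lying on $Z$. Such points are Zariski dense in $Z$, because $Z$ contains $x$ and $\Omega$ has infinite transcendence degree. By \eqref{e:fiber}, $\varphi$ is constant on $Z$. Since $Z$ is irreducible, the claim follows.

Choose a large and divisible integer $N$, and let $f$ be the product of $Nw_j$ general $\CC(x)$-rational elements of $V^{\ge a_j}$, over all $j$. Then $B=(\kappa/N)\dv f$ has degree $\kappa m$. By Bertini's theorem it is lc at $x$, with the same lc centers through $x$ as our pair.

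If $\overline E_\K=F$, the claim gives $Z=\{x\}$, so $\kappa m\ge c^*$. This proves (1).

In (2) we have $\mu_{hx}(\lambda)=\mu_x(h^{-1}\lambda)=\mu_x(\lambda)$ for $h\in H$. So $H$ fixes $E_\K$ pointwise, and acts on $\overline E_\K$. Suppose that this action is nontrivial, hence faithful. By the claim, $x\notin hZ$ for all $h\ne1$. In particular $Z\ne U_\Omega$. The ideals $\ga_j$ are $H$-stable, so each $hZ$ is the center of a divisorial valuation $v_h$ with $v_h(B)\ge A(v_h)$. For some $t$, choose $g\in R_t\otimes\CC(x)$ that vanishes on all the $hZ$ with $h\ne1$, but not at $x$. For small rational $\epsilon>0$, the divisor
\[
(1-\epsilon^2)B+\epsilon\dv g
\]
is klt at $x$, is not lc at any $hx\neq x$, and has degree at most $l-c$. By Proposition~\ref{p:sep}, $\rk_H(l)=|H|$, a contradiction.
\end{proof}

\subsection{A theorem of Helly type}

\begin{thm}\label{t:helly}
Let $H_1,\dots,H_r$ be simple subgroups of $G$, and let $Q\subset G$ normalize each of them. Let $H$ be the group generated by the $H_i$, and let $H^{(i)}$ be the group generated by all of them except $H_i$. Suppose that for each $i$:
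\begin{enumerate}
\item $\rk_{H_i}(l)<|H_i|$ for some integer $l>\kappa m+c$;
\item $\Phi(\B^{H^{(i)}})<\Phi(\B^H)$.
\end{enumerate}
Then there is a $Q$-stable admissible set $\K$ with
\[
\Phi(\K)<\Phi(\B^H)\qquad\text{and}\qquad\trdeg E_\K\le d-(r-1).
\]
\end{thm}
\begin{proof}
Fix a generic point $x$. Choose $M$ so that the minimizer of $\Phi_x$ on each $\B^{H^{(i)}}$ is within $M/r$ of $0$. For $s\in\RR^r_{\ge0}$, let
\[
\K_s:=\{\lambda\in\B:\dist(\lambda,\B^{H_i})\le Ms_i\text{ for all }i\}.
\]
This set is admissible and $Q$-stable, and it contains $0$. Write $\lambda_s=\lambda_{\K_s}(x)$ and $\overline E_s=\overline E_{\K_s}$. Let $\Delta$ be the simplex $\sum s_i=1$. Each $s\in\Delta$ has a coordinate $s_i\ge1/r$, and then $\K_s$ contains the minimizer on $\B^{H^{(i)}}$. By (2),
\begin{equation}\label{e:below}
\Phi(\K_s)<\Phi(\B^H)\qquad(s\in\Delta).
\end{equation}
It therefore suffices to find a strictly increasing chain of $r$ of the fields $\overline E_s$ with $s\in\Delta$. Indeed, these fields are algebraically closed in $F$, so the smallest member of the chain has transcendence degree at most $d-(r-1)$.

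\medskip
\noindent
{\em Step 1: $\lambda_s$ is continuous in $s$.} All the $\lambda_s$ lie in the bounded set $\{\Phi_x\le\Phi_x(0)\}$, so \eqref{e:strong} applies with a single $\eta$. Write $s+\delta=(s_i+\delta)_i$. As $\delta$ decreases to $0$, the values $\Phi_x(\lambda_{s+\delta})$ increase and are bounded by $\Phi_x(\lambda_s)$. By \eqref{e:strong}, the $\lambda_{s+\delta}$ converge. The limit lies in $\K_s$, so it is $\lambda_s$.

Now let $0<\delta<1$. If $s'$ is close enough to $s$, then $(1-\delta)s_i\le s'_i\le s_i+\delta$ for all $i$. Thus $(1-\delta)\lambda_s\in\K_{s'}\subset\K_{s+\delta}$, and \eqref{e:strong} gives
\[
\eta\dist(\lambda_{s'},\lambda_{s+\delta})^2\le\Phi_x((1-\delta)\lambda_s)-\Phi_x(\lambda_{s+\delta}).
\]
The right side tends to $0$ with $\delta$, which proves continuity.

\medskip
\noindent
{\em Step 2: $\overline E_s\subset\overline E_{s'}$ for all $s'$ near $s$.} Suppose that $\dist(\lambda_s,\lambda_{s'})$ is less than half of every gap between the values of $\lambda_s$. A common adapted basis shows that each subspace in the flag of $\lambda_s$ also occurs in the flag of $\lambda_{s'}$. So the field of definition of the first flag is contained in that of the second.

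\medskip
\noindent
{\em Step 3: labels.} Let $s\in\Delta$. We claim that $H$ does not fix $\overline E_s$ pointwise. If it did, \eqref{e:fiber} would show that $\lambda_s$ lies in the set
\[
\{\lambda\in\B:\Phi_x(h\lambda)\le\Phi(\K_s)\text{ for all }h\in H\}.
\]
This set is closed, convex and $H$-stable. Being nonempty, it contains a fixed point of $H$ \cite[Corollary II.2.8]{BH}. This contradicts \eqref{e:below}.

We can therefore choose a label $i(s)$, depending only on the field $\overline E_s$, such that $H_{i(s)}$ does not fix $\overline E_s$ pointwise. If $s_i=0$, then $H_i$ fixes $\lambda_s$, and so fixes $\overline E_s$ pointwise by (1) and Proposition~\ref{p:center}(2). Hence $s_{i(s)}>0$.

\medskip
\noindent
{\em Step 4: a chain.} For $s\in\Delta$ choose $0<\epsilon(s)<s_{i(s)}$ such that Step 2 holds whenever $|s'-s|<2\epsilon(s)$. Let $O_s\subset\Delta$ be the open ball of radius $\epsilon(s)$ about $s$. If $O_s$ meets $O_{s'}$ and $\epsilon(s)\ge\epsilon(s')$, then $\overline E_s\subset\overline E_{s'}$.

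Let $W_i$ be the union of the $O_s$ with $i(s)=i$. The open sets $W_1,\dots,W_r$ cover $\Delta$, and $W_i$ misses the face $s_i=0$. They have a common point, by the Knaster--Kuratowski--Mazurkiewicz argument. Namely, a subordinate partition of unity is a map $\Delta\to\Delta$ that sends each face into itself, so it is surjective, and a preimage of the barycenter lies in every $W_i$. We obtain $r$ balls with a common point and distinct labels. Their fields are distinct and pairwise comparable, so they form the required chain.
\end{proof}

\section{The groups $S_n$ and $A_n$}\label{s:alt}

\subsection{Small alternating subgroups}

For $I\subset\{1,\dots,n\}$, let $A_I\subset G$ be the alternating group on $I$, and write $A_k=A_{\{1,\dots,k\}}$.

\begin{lemma}\label{l:rep}
Let $\rho$ be an irreducible representation of $A_n$ with $\dim\rho\le N^n$. If $1\le k\le n/(12N)$, then $\dim\rho^{A_k}\ge(12N)^{-k}\dim\rho$.
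\end{lemma}
\begin{proof}
The representation $\rho$ occurs in a Specht module $S^\pi$ of dimension at most $2N^n$. After transposing $\pi$ if necessary, its first row, of length $a$, is at least as long as its first column. All hook lengths are then at most $2a$, so
\[
2N^n\ge n!/(2a)^n\ge2\big(n/(2ea)\big)^n .
\]
Thus $a\ge n/(6N)\ge2k$. The module $S^\pi$ has a nonzero $S_a$-fixed vector. If $S^\pi$ splits over $A_n$, then a transposition in $S_a$ exchanges the two summands. So in any case $\rho$ has an $A_a$-fixed vector $v$, which we take to have norm $1$ for an invariant inner product.

Let $\Pi$ be the orthogonal projection onto $\rho^{A_k}$. By Schur's lemma, $\dim\rho^{A_k}/\dim\rho$ is the average of $\|\Pi gv\|^2$ over $g\in A_n$. We have $\|\Pi gv\|=1$ whenever $\{1,\dots,k\}\subset g\{1,\dots,a\}$. So the average is at least $\binom ak/\binom nk\ge(a/2n)^k\ge(12N)^{-k}$.
\end{proof}

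\begin{lemma}\label{l:scale}
Suppose that $|G|\ge40^n$. There is an integer $u>4c$ such that
\[
\rk_G(u)\ge40^n\qquad\text{and}\qquad\rk_G(tu)\le(250t)^n\quad\text{for all integers }t\ge1 .
\]
\end{lemma}
\begin{proof}
Apply \S\ref{s:filt} with $m=4c$, $\kappa=1/9$ and $\K=\B$. By Proposition~\ref{p:growth}, $R_m\ne0$ and $\kappa m<c^*$. By Proposition~\ref{p:center}(1), the $G$-stable field $E_\B$ has transcendence degree less than $d$. So $G$ fixes it pointwise, by Lemma~\ref{l:fano}. We now combine \eqref{e:trivial} with Lemma~\ref{l:value}(2), taking the trivial subgroup and $\theta=1/9$ in the latter:
\[
\rk_G(4c)\le\exp\Phi(\B)\le\Big(\frac{e}{1-e^{-1/9}}\Big)^d<26^n .
\]
Let $u$ be the least integer greater than $4c$ with $\rk_G(u)\ge40^n$. Then $u\ge5$, $u-1\ge4c$ and $\rk_G(u-1)<40^n$. By Lemma~\ref{l:rank}(4) and Proposition~\ref{p:growth},
\[
\rk_G(tu)\le40^n\Big(1+\frac{4tu}{u-1}\Big)^n\le(250t)^n.\qedhere
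\]
\end{proof}

\begin{prop}\label{p:small}
Let $u$ be as in Lemma~\ref{l:scale}, and let $C_1=e^{48000}$. For $1\le k\le n/3000$ and $l\in\{u,2u\}$,
\[
\rk_{A_k}(l)\le(C_1n/k)^k .
\]
\end{prop}
\begin{proof}
Let $t=\lfloor n/(3000k)\rfloor$, so that $t\ge n/(6000k)$. By Lemmas~\ref{l:scale} and~\ref{l:rank}(1), every irreducible constituent of $R_{tu}$ has dimension at most $(250t)^n$. By Lemma~\ref{l:rep},
\[
\dim R_{tu}^{A_k}\ge(3000t)^{-k}D(tu)\ge(k/n)^kD(tu).
\]
Lemma~\ref{l:rank}(3) and Proposition~\ref{p:growth} now give
\[
\rk_{A_k}(l)\le\Big(\frac nk\Big)^k\frac{D(tu+l)}{D(tu)}\le\Big(\frac nk\Big)^ke^{8n/t}\le\Big(\frac{C_1n}k\Big)^k.\qedhere
\]
\end{proof}

The bound in Proposition~\ref{p:small} drops below $|A_k|$ when $k$ is a large multiple of $\sqrt n$. This is the source of the error term in Theorem~\ref{it:rc}.

\subsection{The recursion}

\begin{para}
Fix $0<\epsilon<1/3000$ with $(C_1/\epsilon)^\epsilon<1.02$, and set
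\[
j:=\lfloor\epsilon n\rfloor,\qquad k:=\lceil\sqrt{eC_1n}\,\rceil .
\]
\end{para}

\begin{prop}\label{p:rec}
There is an absolute constant $n_0$ such that for all $n\ge n_0$,
\[
\rc(A_n)\ge\rc(A_{n-j})+j-k .
\]
\end{prop}
\begin{proof}
For large $n$ we have $|G|\ge40^n$, $5\le k<j$ and $(C_1n/j)^j\le1.03^n$. By Proposition~\ref{p:small},
\begin{equation}\label{e:two}
\rk_{A_j}(u)\le1.03^n\qquad\text{and}\qquad\rk_{A_k}(2u)\le(k/e)^k<|A_k| .
\end{equation}
Let $Q=A_{\{j+1,\dots,n\}}$. The subgroup $A_j\times Q$ has index $2\binom nj\le2^n$ in $G$. By Lemma~\ref{l:rank}(2), $40^n\le2^n\cdot1.03^{2n}\rk_Q(u)^2$, so
\begin{equation}\label{e:Q}
\rk_Q(u)\ge4.3^n .
\end{equation}
We apply \S\ref{s:filt} with $m=u$ and $\kappa=1$. Lemma~\ref{l:value}(2), with $\theta=\log2$, gives
\begin{equation}\label{e:H}
\exp\Phi(\B^{A_j})\le1.03^{2n}\cdot4^d<4.25^n .
\end{equation}

We claim that $\Phi(\B^{A_{j-1}})<\Phi(\B^{A_j})$. The number $\Phi(\B^{A_I})$ depends only on $|I|$, since $\Phi_{gx}(g\lambda)=\Phi_x(\lambda)$ and the minimum does not depend on the generic point. Fix $x$, and let $\lambda_I$ be the minimizer of $\Phi_x$ on $\B^{A_I}$. If the claim fails, then uniqueness gives $\lambda_I=\lambda_{I\setminus\{i\}}$ whenever $|I|=j$ and $i\in I$. Any two sets of size $j$ are joined by a sequence of exchanges of one element. So all the $\lambda_I$ with $|I|=j$ equal a single filtration, which is then fixed by $G$. Lemma~\ref{l:value}(1) and \eqref{e:H} give $\rk_G(u)<4.25^n$, contrary to the choice of $u$. This proves the claim.

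For $k\le i\le j$, let $H_i=A_{\{1,\dots,k-1,i\}}$. These $j-k+1$ simple groups are conjugate to $A_k$ and commute with $Q$. They generate $A_j$, and those other than $H_i$ generate $A_{\{1,\dots,j\}\setminus\{i\}}$. Hypothesis (1) of Theorem~\ref{t:helly} holds by \eqref{e:two}, since $2u>u+c$. Hypothesis (2) is the claim. We obtain a $Q$-stable admissible set $\K$ with
\[
\exp\Phi(\K)<4.25^n\qquad\text{and}\qquad\trdeg E_\K\le d-(j-k).
\]
The group $Q\cong A_{n-j}$ preserves $E_\K$. By \eqref{e:trivial} and \eqref{e:Q} it acts nontrivially, hence faithfully. As $E_\K\subset F$ is the function field of a rationally connected variety, $\rc(A_{n-j})\le d-(j-k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:rc}]
Let $\delta(n)=n-\rc(A_n)$. For $n\ge n_0$, Proposition~\ref{p:rec} says that $\delta(n)\le\delta(n-j)+k$. Here $5\le n-j\le(1-\epsilon/2)n$ and $k\le2\sqrt{eC_1n}$. Choose $C\ge\sqrt{n_0}$ with
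\[
C\sqrt{1-\epsilon/2}+2\sqrt{eC_1}\le C .
\]
Then $\delta(n)\le C\sqrt n$ for all $n\ge5$, by induction.

For the upper bound, let $k$ now be the largest integer with $k(k+1)/2<n$, so that $k+1\ge\sqrt{2n}-\frac12$. At a point of $X_{n,k}$ where the Jacobian matrix has rank less than $k$, the coordinates would take fewer than $k$ distinct values. The equations would then force all of them to vanish, by Vandermonde's determinant. So $X_{n,k}$ is a smooth complete intersection of dimension $n-1-k>0$. It is Fano by adjunction, hence rationally connected. It does not contain $(1:\cdots:1)$, the only $A_n$-fixed point of $\Pb^{n-1}$, so $S_n$ acts faithfully on it.
\end{proof}

\subsection{Classical problems and congruence covers}

\begin{lemma}\label{l:sub}
Let $A_n$ act on a variety $X$, where $n\ge5$. Suppose that it acts faithfully on a stable, rationally connected subvariety $X_0$ that meets the smooth locus of $X$. Then the cover $X\to X/A_n$ has essential dimension at least $\rc(A_n)$.
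\end{lemma}
\begin{proof}
Let $E\subset\CC(X)$ be a stable subfield on which $A_n$ acts faithfully. Let $v$ be the order of vanishing along $X_0$, or the trivial valuation if $X_0=X$. Its residue field is purely transcendental over $\CC(X_0)$. So the residue field $E_0$ of $v|_E$ is the function field of a rationally connected variety, and $\trdeg E_0\le\trdeg E$. The valuation $v|_E$ is $A_n$-invariant, and is trivial or discrete of residue characteristic $0$. Hence the kernel of the action on $E_0$ is cyclic. It is also normal, so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:ed}]
Restricting an action from $S_n$ to $A_n$ does not increase essential dimension. The first assertion is thus Lemma~\ref{l:sub} for $X=X_0=\mathbb A^n$, together with Theorem~\ref{it:rc}.

For the second, note that $2g+2\in\{n,n+1\}$. Hyperelliptic Jacobians give a map $\M_{0,2g+2}\to\A_{g,2}$, which is equivariant for the Jordan--Dickson embedding (see \cite{FKW}). The closure $X_0$ of its image is unirational. The polarized Jacobian of a general hyperelliptic curve of genus $g\ge2$ has automorphism group $\{\pm1\}$. So a general point of $X_0$ is a smooth point of $\A_{g,2}$ with trivial stabilizer, and Lemma~\ref{l:sub} applies again.
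\end{proof}

\begin{proof}[Proof of Corollary~\ref{ic:normal}]
The maximal rationally connected fibration $X\dashrightarrow S$ is equivariant, and $S$ is not uniruled \cite{GHS}. If $A_n$ acted trivially on $S$, it would act faithfully on a general fiber, contrary to Theorem~\ref{it:rc}. So it acts faithfully on $S$. Finally, $\E$-versality passes to faithful equivariant images, directly from its definition in \cite{FKW}.
\end{proof}

\end{document}
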